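\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\fm}{\mathfrak{m}}
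\newcommand{\ol}{\overline}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{A vector field argument for the geometric Bombieri--Lang conjecture on ramified covers of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short algebraic proof of Gao's theorem that the geometric Bombieri--Lang conjecture holds in characteristic 0 for every projective variety admitting a finite morphism to an abelian variety. The jets of the rational points are integral curves of a single vector field, and an auxiliary polynomial shows that such curves seldom meet the ramification locus. The proof uses no entire curves, Nevanlinna theory, semistable reduction or minimal models, and it needs no case distinction according to the trace.
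\end{abstract}

\tableofcontents

\section{Introduction}
The Bombieri--Lang conjecture predicts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense. Faltings proved it for curves and for subvarieties of abelian varieties \cite{Fa83,Fa94}.

Over a function field one has to allow for the points coming from constant subvarieties. Xie and Yuan gave a precise formulation in characteristic 0 in \cite[Conjecture 1.1]{XY1}. The classical cases, in various forms, are curves \cite{Man,Gra}, varieties with ample cotangent bundle \cite{Nog}, and subvarieties of abelian varieties \cite{Ray,Bu92,Hru}.

Suppose now that $X$ has a finite morphism to an abelian variety $A$. Xie and Yuan proved the conjecture when $X$ is hyperbolic \cite{XY1} and when $A$ has trivial trace \cite{XY2}. Gao \cite{Gao1} then proved it with neither assumption; see \cite{Xie} for a survey. All three proofs construct entire curves as limits of sections.

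This article proves Gao's theorem by differentiating the sections instead. The statement is in \S\ref{result}. It is reduced to a height inequality in \S\ref{setup}, the idea is explained in \S\ref{idea}, and the relation to earlier work is discussed in \S\ref{earlier}.

\subsection{The main result}\label{result}
Let $X$ be a projective variety over a field $K$. Its \emph{special set} $\Sp(X)$ is the smallest closed subset of $X$ whose base change to $\ol K$ contains the image of every non-constant rational map to $X_{\ol K}$ from an abelian variety over $\ol K$.

\begin{theorem}[{\cite[Theorem 1.1]{Gao1}}]\label{main}
Let $K/k$ be a finitely generated extension of fields of characteristic $0$, with $k$ algebraically closed in $K$. Suppose that the projective $K$-variety $X$ admits a finite morphism to an abelian variety over $K$. Put $\Sigma=(X\setminus\Sp(X))(K)$, and write $Z$ for its Zariski closure. Then there are distinct closed subvarieties $Z_1,\dots,Z_r$ of $Z$, among them all the irreducible components of $Z$, with the following properties.
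\begin{enumerate}[label=\normalfont(\arabic*),leftmargin=*]
\item The normalization $Z_i'$ of $Z_i$ is $K$-isomorphic to $T_{i,K}$ for a projective $k$-variety $T_i$.
\item Each point of $\Sigma$ is, for some $i$, the image of a point of $T_i(k)$ under $T_{i,K}\simeq Z_i'\to X$.
\end{enumerate}
\end{theorem}

\subsection{Basic setups}\label{setup}
The heart of the proof is the following case of Vojta's height inequality. It is proved in \S\ref{jets} and \S\ref{height}.

\begin{theorem}\label{vojta}
Let $K$ be the function field of a smooth projective curve $B$ over an algebraically closed field $k$ of characteristic $0$. Let $X$ be a smooth projective variety over $K$, and let $f\colon X\to A$ be a morphism to an abelian variety which is generically finite onto its image. Let $L$ be an ample line bundle on $X$ and let $\varepsilon>0$. Then there is a proper closed subset $E\subset X$ such that
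\begin{equation}\label{ineq}
h_{K_X}(x)\leq\varepsilon h_L(x)+O(1)
\end{equation}
for all $x\in(X\setminus E)(K)$.
\end{theorem}

\begin{corollary}\label{bounded}
Let $K$ be as in Theorem \ref{vojta}. Let $X$ be a projective $K$-variety of general type with a finite morphism to an abelian variety. Then the points of $X(K)$ outside some proper closed subset have bounded height.
\end{corollary}
\begin{proof}
Apply Theorem \ref{vojta} to a resolution $\widetilde X$ of $X$. As $K_{\widetilde X}$ is big, $cK_{\widetilde X}-L$ is effective for some integer $c>0$. So $h_L\leq c\,h_{K_{\widetilde X}}+O(1)$ outside a proper closed subset, and it suffices to take $\varepsilon<1/c$.
\end{proof}

In \S\ref{final} we pass from Corollary \ref{bounded} to Theorem \ref{main}, with $k$ and the transcendence degree arbitrary.

\subsection{Key idea: a vector field}\label{idea}
Fix a nonzero $k$-derivation $\delta$ of $K$. As a model, take a double cover given locally by $y^2=\theta$, and suppose that all the sections $f(x)$ are integral curves of one vector field $D$ lifting $\delta$. Along such a section we have $2y\,\delta y=D\theta$. So whenever $x$ meets the ramification divisor, $f(x)$ passes through the locus $\theta=D\theta=0$, which one expects to have codimension 2.

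Counting dimensions gives a polynomial of degree $d$ which vanishes along this locus to order $Nd$ in the direction of $D$, where $N$ is as large as we like. An integral curve on which this polynomial is not identically zero can therefore meet the locus only $O(h_L(x)/N)$ times.

In general there is no such vector field on $A$. But the Lang--N\'eron theorem provides one on the Zariski closure of the jets of $A(K)$, which is a finite-dimensional algebraic group. We work on the closure $W$ of the jets of the points under consideration, and prove three estimates.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The height $h_{K_X}(x)$ is at most the ramification along $x$ of a cover of $W$, up to $O(1)$.
\item The ramification at each point of $B$ is bounded.
\item It is nonzero at no more than $\varepsilon h_L(x)+O(1)$ points of $B$.
\end{enumerate}

\subsection{Relation to earlier work}\label{earlier}
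The proof in \cite{Gao1} depends on the limit theorems of \cite{XY2} for linear entire curves and on Yamanoi's second main theorem \cite{Yam}. When the trace is nontrivial, the limit curve may lie in a degenerate fibre of a family of covers. To handle this, Gao uses flattening, weak semistable reduction, the existence of canonical models, a theorem of Hacon--McKernan and a lemma on limits of tangent spaces. We take no limit, so no degenerate fibre appears. Apart from basic facts on algebraic groups, N\'eron models and Hilbert schemes, we use resolution of singularities, the Lang--N\'eron theorem, and, in \S\ref{final} only, two classical theorems of Kawamata and Matsumura.

The individual ideas have precedents.
\begin{itemize}[leftmargin=*]
\item The finite-dimensionality of the closure of the jets (Lemma \ref{stable}) is Buium's idea \cite{Bu92}, which goes back to Manin \cite{Man}. We apply it at closed points of $B$ as well as at the generic point.
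\item Bounds for multiplicities like Lemma \ref{mult} are due to Buium--Voloch \cite{BV} and Buium \cite{Bu94} for trivial trace, and to Noguchi--Winkelmann \cite{NW} for constant $A$.
\item Viewing the tangent spaces of $W$ as submodules of one differential module is the method of Pillay--Ziegler \cite{PZ}.
\item The passage from ramification to tangency is the starting point of \cite{Gao1}. Related arguments were used for tori by Corvaja--Zannier \cite{CZ} and for entire curves by Noguchi--Winkelmann--Yamanoi \cite{NWY}.
\item Lemma \ref{aux} is a version for vector fields of Yamanoi's auxiliary section argument in codimension 2 \cite{Yam}. For abelian varieties over function fields, Gao \cite{Gao2} recently proved GCD and abc inequalities with arbitrary trace, by uniform Nevanlinna estimates.
\item The deduction in \S\ref{final} follows the plan of \cite[\S4]{XY1} and \cite[\S4]{Gao1}.
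\end{itemize}
What we add is the combination of these ideas on the closure of the jets, which makes each step elementary. No result of \cite{XY1,XY2,Gao1,Gao2} is used.

Proofs of Vojta's conjecture in much greater generality have very recently been announced in \cite{Peng,OAI}. We know these preprints only through citations, notably in \cite{LZZ}, so we cannot compare their methods with ours. They may well contain Theorem \ref{vojta}, and we claim no priority for its statement.

\subsection{Notations and terminology}\label{notation}
All fields have characteristic 0. Varieties are integral, separated and of finite type. A projective variety is \emph{of general type} if it is geometrically integral and a resolution of it has big canonical bundle.

For $K/k$ as in Theorem \ref{main} and an abelian variety $A$ over $K$, we write $A_0$ for the \emph{$K/k$-trace}. It is an abelian variety over $k$ with a closed immersion of groups $A_{0,K}\to A$. For any abelian variety $A'$ over $k$, every homomorphism $A'_K\to A$ comes from a $k$-homomorphism $A'\to A_0$. The Lang--N\'eron theorem says that $A(K)/A_0(k)$ is finitely generated. See \cite{Con} for these facts.

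In \S\ref{jets} and \S\ref{height}, the data $k,B,K,A$ are as in Theorem \ref{vojta}, and $\delta$ is a fixed nonzero $k$-derivation of $K$. Its kernel is $k$. For $g\in K$, let $\deg g$ be the number of poles of $g$, counted with multiplicity. We identify a section of a $B$-scheme with its generic point. For a function $u$ regular at a $K$-point $w$, we write $u(w)\in K$ for its value.

Let $B^\circ\subset B$ be a dense open subset on which $\delta$ is regular and nowhere zero. A \emph{vector field} on a $B^\circ$-scheme $\CW$ will mean a derivation $D$ of $\CO_\CW$ extending $\delta$. A section $w\colon B^\circ\to\CW$ is an \emph{integral curve} of $D$ if
\begin{equation}\label{curve}
(Du)(w)=\delta(u(w))
\end{equation}
for every function $u$ regular at the generic point of $w$.

\section{Jets of rational points}\label{jets}
In this section we construct the vector field and bound the intersection multiplicities of its integral curves.

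\subsection{Jet schemes}
Let $\CA\to B$ be the N\'eron model of $A$. It is a smooth quasi-projective group scheme with $\CA(B)=A(K)$. Let $\CJ_n\to B$ be the scheme of $n$-jets of sections of $\CA$. Explicitly, if $p_1,p_2$ are the projections to $B$ from the $n$-th infinitesimal neighbourhood of the diagonal in $B\times B$, then $\CJ_n$ is the Weil restriction of $p_2^*\CA$ along $p_1$ \cite[\S7.6]{BLR}. We use the following standard properties, which express the rules of Taylor expansion.
\begin{enumerate}[label=(J\arabic*),leftmargin=*]
\item\label{J1} $\CJ_n$ is a smooth separated commutative group scheme of finite type over $B$, and $\CJ_0=\CA$. The truncation $\CJ_{n+1}\to\CJ_n$ is a homomorphism whose kernel is a vector bundle. Taking jets gives homomorphisms $j_n\colon A(K)\to\CJ_n(B)$ compatible with truncation.
\item\label{J2} Let $\partial$ be a derivation of $\CO_{B'}$, where $B'\subset B$ is open. A regular function $u$ on an open subset $\CU$ of $\CJ_n|_{B'}$ has a \emph{total derivative} $\partial u$. This is a regular function on the inverse image of $\CU$ in $\CJ_{n+1}$, and $(\partial u)(j_{n+1}a)=\partial(u(j_na))$ whenever $j_na$ meets $\CU$. The same holds on the generic fibres, with $\partial=\delta$.
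\item\label{J3} If $U\subset A$ is an affine open subset with coordinates $u_1,\dots,u_s$, then its inverse image in $\CJ_{n,K}$ is affine with coordinates $\delta^iu_l$, where $0\leq i\leq n$ and $1\leq l\leq s$.
\end{enumerate}

Let $b$ be a point of $B$, closed or generic. Define $G_{n,b}$ to be the Zariski closure of the subgroup $\{(j_na)(b): a\in A(K)\}$ in the fibre $\CJ_{n,b}$. It is an algebraic group over the residue field of $b$.

\begin{lemma}\label{stable}
For each $b$, the truncation $G_{n+1,b}\to G_{n,b}$ is an isomorphism for all large $n$.
\end{lemma}
\begin{proof}
Extend scalars to an algebraic closure $\kappa$ of the residue field, and write $G_n=G_{n,b}$. The truncations between these groups have closed dense image, so they are surjective. By \ref{J1} their kernels are commutative and unipotent, hence vector groups. It therefore suffices to bound the dimension of $U_n=\ker(G_n\to G_0)$.

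There is an exact sequence of $\kappa$-vector spaces
\[
\Hom(G_n,\Ga)\longrightarrow\Hom(U_n,\Ga)\longrightarrow\Ext^1(G_0,\Ga),
\]
where $\Ext^1$ is taken among commutative algebraic groups. The middle term has dimension $\dim U_n$. The last term is independent of $n$, and it is finite-dimensional. Indeed, $G_0$ is a successive extension of a finite group, an abelian variety and copies of $\Ga$ and $\mathbb G_m$. Moreover $\Ext^1(H,\Ga)$ equals $H^1(H,\CO_H)$ when $H$ is an abelian variety, and vanishes for the other factors \cite[Chapter VII]{Ser}.

It remains to bound the first term. The inclusion of the trace extends to $A_0\times B\to\CA$. Taking jets of constant sections gives a homomorphism $A_{0,\kappa}\to G_n$, which sends $a\in A_0(k)$ to $(j_na)(b)$. Any homomorphism $G_n\to\Ga$ kills its image, because $A_0$ is an abelian variety. By density, such a homomorphism is determined by its values on a fixed finite set of generators of $A(K)/A_0(k)$. So $\dim\Hom(G_n,\Ga)$ is bounded independently of $n$.
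\end{proof}

\subsection{The vector field}\label{field}
Let $\eta$ be the generic point of $B$. From now on, fix $n$ such that $G_{n+1,\eta}\to G_{n,\eta}$ is an isomorphism, and put
\[
\CJ=\CJ_n,\qquad J=\CJ_K,\qquad G=G_{n,\eta},\qquad j=j_n,\qquad\Gamma=j(A(K)).
\]
Thus $\Gamma$ is a Zariski dense subgroup of $G(K)$, and all its elements are sections of $\CJ$ over the whole of $B$. Call a reduced closed subscheme $W\subset J$ a \emph{$\Gamma$-subscheme} if $\Gamma\cap W$ is dense in $W$. Since $\Gamma$ is a group, the translate $W-w$ by any $w\in\Gamma$ is again a $\Gamma$-subscheme.

\begin{lemma}\label{derivation}
On a $\Gamma$-subscheme $W$ there is a unique derivation $D$ of $\CO_W$ which extends $\delta$ and satisfies \eqref{curve} for all $w\in\Gamma\cap W$. The ideal of any $\Gamma$-subscheme contained in $W$ is stable under $D$.
\end{lemma}
\begin{proof}
Given a local function $u$ on $W$, lift it locally to $J$ and take its total derivative. Restrict the result to $G_{n+1,\eta}\simeq G$, and then to $W$. By \ref{J2} this gives a function $Du$ satisfying \eqref{curve}. As $\Gamma\cap W$ is dense and $W$ is reduced, \eqref{curve} determines $Du$. It also implies the Leibniz rule and the last assertion.
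\end{proof}

Let $\CW$ be the closure of $W$ in $\CJ$, with its reduced structure. It is of finite type over $B$. So for a small enough $B^\circ$, the derivation $D$ is a vector field on $\CW^\circ=\CW|_{B^\circ}$. Every $w\in\Gamma\cap W$ is then an integral curve.

\subsection{Boundedness of multiplicities}
\begin{lemma}\label{mult}
Let $W$ be a $\Gamma$-subscheme, and let $u$ be a regular function on an open subset $\CU\subset\CW$. There is a constant $C$ such that
\[
\ord_b u(w)\leq C
\]
for all $b\in B(k)$ and $w\in\Gamma\cap W$ with $w(b)\in\CU$ and $u(w)\neq0$.
\end{lemma}
\begin{proof}
First let $b\in B^\circ$. The closed subsets $\{u=Du=\dots=D^su=0\}$ of $\CU\cap\CW^\circ$ decrease with $s$, so they are constant for $s\geq C$, say. If $\ord_bu(w)>C$, then by \eqref{curve} the point $w(b)$ lies in the $C$-th subset, and hence in all of them. Then $u(w)$ vanishes to infinite order at $b$, so $u(w)=0$.

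Now fix one of the finitely many points $b\notin B^\circ$, and choose a derivation $\partial$ which is regular and nonzero at $b$. After covering $\CU$ by finitely many open subsets, we may assume that $u$ is the restriction of a function on an open subset $\CU'$ of $\CJ$. By \ref{J2}, $\partial^su$ gives a regular function on the inverse image of $\CU'$ in $G_{n+s,b}$. By Lemma \ref{stable}, there is a single $n'\geq n$ such that all the $\partial^su$ can be regarded as functions on the inverse image of $\CU'$ in $G_{n',b}$. For $w=ja$, the value of $\partial^su$ at $(j_{n'}a)(b)$ is the value of $\partial^s(u(w))$ at $b$. The argument of the first paragraph now applies to the subsets $\{u=\partial u=\dots=\partial^su=0\}$ of this Noetherian space.
\end{proof}

\section{The height inequality}\label{height}
We prove three lemmas on derivations in \S\ref{lemmas}. They do not involve abelian varieties. The proof of Theorem \ref{vojta} occupies the remaining three subsections.

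\subsection{Three key lemmas}\label{lemmas}
A \emph{differential module} is a finite-dimensional $K$-vector space $M$ with an additive map $D\colon M\to M$ such that $D(gv)=\delta(g)v+gDv$ for $g\in K$ and $v\in M$.

\begin{lemma}\label{module}
Let $\CM$ be a vector bundle on $B$ whose generic fibre $M$ is a differential module. The quotient bundles $\CM/\CN$ for which $\CN_K$ is stable under $D$ have degree bounded above.
\end{lemma}
\begin{proof}
We have to bound $\deg\CN$ from below. Passing to exterior powers, we may assume that $\CN$ has rank one. By the Jordan--H\"older theorem, the stable lines in $M$ fall into finitely many isomorphism classes of differential modules. Hence there are $c_1,\dots,c_s\in K$ such that every stable line is spanned by a solution of one of the equations $Dv=c_iv$. The solutions in $M$ of each equation form a $k$-vector space of dimension at most $\dim_KM$. So there is a divisor $H$ on $B$ such that all these solutions lie in $H^0(B,\CM(H))$. As $\CN$ is saturated in $\CM$, the line bundle $\CN(H)$ has a nonzero section, and $\deg\CN\geq-\deg H$.
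\end{proof}

In the next two lemmas, $\CW^\circ$ is any $k$-variety over $B^\circ$ with a vector field $D$. It may be singular.

\begin{lemma}[tangency]\label{tangent}
Let $\phi\colon\CY^\circ\to\CW^\circ$ be a dominant generically finite morphism from a smooth $k$-variety. There is a closed subset $\CZ\subset\CW^\circ$ of codimension at least $2$ with the following property. Let $y\colon B^\circ\to\CY^\circ$ be a section such that $\phi$ is \'etale at the generic point of $y$ and $w=\phi\circ y$ is an integral curve. Then
\[
\Supp\,y^*\Omega_{\CY^\circ/\CW^\circ}\subset w^{-1}(\CZ).
\]
\end{lemma}
\begin{proof}
The derivation $D$ extends uniquely to the function field of $\CY^\circ$. Let $\Delta$ be the smallest effective divisor such that $D$ is a section of $T_{\CY^\circ}(\Delta)$. Let $\CI$ be the set of points of $\Delta$ at which this section vanishes. By minimality $\CI$ contains no component of $\Delta$, so it has codimension at least 2. Let $\CZ$ be the closure of $\phi(\CI)$.

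Since $\phi$ is \'etale at the generic point of $y$, the derivation $D$ is regular there, and \eqref{curve} holds for $y$. Indeed, its two sides are derivations in $u$ which agree on functions pulled back from $\CW^\circ$.

Let $b\in B^\circ(k)$ with $w(b)\notin\CZ$, and let $e$ be a local equation of $\Delta$ at $y(b)$. For every $u$ regular at $y(b)$ we have
\[
(eDu)(y)=e(y)\,\delta(u(y)),
\]
and $\delta(u(y))$ is regular at $b$. If $y(b)$ were on $\Delta$, then $eD$ would vanish at $y(b)$, that is, $y(b)\in\CI$. This is excluded, so $D$ is regular at $y(b)$.

Thus $D$ preserves the local ring of $\CY^\circ$ at $y(b)$, the local ring of $\CW^\circ$ at $w(b)$, and the ideal of the section $y$. The Lie derivative $u\,{\rm d}v\mapsto Du\,{\rm d}v+u\,{\rm d}(Dv)$ therefore induces an additive operator $\nabla$ on the torsion $\CO_{B,b}$-module $(y^*\Omega_{\CY^\circ/\CW^\circ})_b$, with $\nabla(g\omega)=\delta(g)\omega+g\nabla\omega$. This formula shows that the annihilator of the module is stable under $\delta$. In characteristic 0, a nonzero $\delta$-stable ideal of $\CO_{B,b}$ is the unit ideal. So the module is zero.
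\end{proof}

\begin{lemma}[auxiliary polynomial]\label{aux}
Let $\CU\subset\CW^\circ$ be an affine open subset with coordinate ring $R=k[u_1,\dots,u_s]$, and let $\CZ\subset\CU$ be a closed subset of codimension at least $2$. For every integer $N\geq1$ there is a nonzero $P\in R$ such that
\[
\#\,w^{-1}(\CZ)\leq\frac1N\sum_{l=1}^s\deg u_l(w)
\]
for every integral curve $w$ which meets $\CU$ and satisfies $P(w)\neq0$.
\end{lemma}
\begin{proof}
We may assume that $\CZ$ is nonempty, so that $m=\dim\CU\geq2$. Let $R_d\subset R$ be the space of polynomials of degree at most $d$ in the $u_l$. Then $\dim R_d\geq d^m/m!$, whereas the space $R_d|_\CZ$ of restrictions to $\CZ$ has dimension $O(d^{m-2})$. Choose $c\geq0$ with $Du_l\in R_{c+1}$ for all $l$, so that $DR_d\subset R_{d+c}$. Consider the $k$-linear map
\[
R_d\longrightarrow\bigl(R_{d+cNd}|_\CZ\bigr)^{\oplus Nd},\qquad P\longmapsto\bigl(D^iP|_\CZ\bigr)_{0\leq i<Nd}.
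\]
For fixed $N$, its target has dimension $O(d^{m-1})$. So for large $d$ its kernel contains some $P\neq0$.

By \eqref{curve}, the function $P(w)\in K^\times$ vanishes to order at least $Nd$ at each point of $w^{-1}(\CZ)$. On the other hand, it has at most $d\sum_l\deg u_l(w)$ poles on $B$.
\end{proof}

\subsection{Step 1: reductions}\label{step1}
We begin the proof of Theorem \ref{vojta}. Normalize $h_L$ so that $h_L\geq1$. For $x\in X(K)$, put
\[
w=j(f(x))\in\Gamma,\qquad\tilde x=(x,w)\in(X\times_KJ)(K).
\]
Call a closed subset $Y\subset X\times_KJ$ \emph{good} if \eqref{ineq} holds for all $x$ outside a proper closed subset of $X$ such that $\tilde x\in Y$. We must show that $X\times_KJ$ is good.

Suppose not, and let $Y$ be a minimal closed subset which is not good. Then $Y$ is irreducible, it dominates $X$, and the points $\tilde x$ lying on $Y$ are dense in it. We say that a statement holds for \emph{general} $x$ if it holds whenever $\tilde x$ lies in a suitable dense open subset of $Y$. The complement of such an open subset is good by minimality. So we reach a contradiction once we prove \eqref{ineq} for general $x$. All constants below are independent of $x$.

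Let $W$ be the image of $Y$ in $J$. It is closed because $X$ is projective, and it is an integral $\Gamma$-subscheme. Take $\CW$, $B^\circ$ and $D$ as in \S\ref{field}. The morphism $Y\to W$ is generically finite, because $Y$ is contained in $X\times_AJ$ and dominates $X$.

Choose a projective model $\CX\to B$ of $X$ which is smooth over $k$. Let $\CY$ be a resolution of singularities of the closure of $Y$ in $\CX\times_B\CJ$. We obtain dominant $B$-morphisms
\[
\CX\xleftarrow{\ \ p\ \ }\CY\xrightarrow{\ \ \phi\ \ }\CW,
\]
where $\phi$ is proper and generically finite. For general $x$, the point $\tilde x$ lifts to a $K$-point $y$ of $\CY$ at which $p$ is smooth and $\phi$ is \'etale. As $w$ is a section of $\CW$ and $\phi$ is proper, $y$ extends to a section $B\to\CY$. Define sheaves on $B$ by
\[
\CE=x^*\Omega_{\CX/B},\qquad\CF=y^*\Omega_{\CY/B},\qquad\CR=y^*\Omega_{\CY/\CW}.
\]
The sheaf $\CR$ is torsion, and it measures the ramification of $\phi$ along $y$. A morphism from a smooth $k$-variety to $B$ is smooth along any section. Hence $\CE$ and $\CF$ are vector bundles, and
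\[
\deg\CE=\deg x^*\omega_{\CX/B}=h_{K_X}(x)+O(1).
\]

\subsection{Step 2: from the height to the ramification}\label{step2}
We show that for general $x$,
\begin{equation}\label{first}
h_{K_X}(x)\leq\length\CR+O(1).
\end{equation}

Let $\fm$ be the maximal ideal of $\CO_{G,0}$. By Lemma \ref{derivation} it is stable under $D$, so the cotangent space $M=\fm/\fm^2$ is a differential module. Let $\CM$ be the image of $0^*\Omega_{\CJ/B}$ in $M$, where $0$ is the zero section. This is a vector bundle on $B$ with generic fibre $M$, and it does not depend on $x$.

Translation by $w$ identifies $0^*\Omega_{\CJ/B}$ with $w^*\Omega_{\CJ/B}$. So there is an exact sequence
\[
0^*\Omega_{\CJ/B}\longrightarrow\CF\longrightarrow\CR\longrightarrow0.
\]
Since $\phi$ is \'etale at the generic point of $y$, the generic fibre $\CF_K$ is the cotangent space of $W$ at $w$. After translation, this is $\fm/(\fm^2+\mathfrak a)$, where $\mathfrak a\subset\fm$ is the ideal of $W-w$ in $\CO_{G,0}$. As $\CF$ is torsion-free, the first arrow factors through a map $\CM\to\CF$. Let $\CQ$ be its image.

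Now $W-w$ is a $\Gamma$-subscheme, so $\mathfrak a$ is stable under $D$ by Lemma \ref{derivation}. Thus $\CQ$ is a quotient of $\CM$ to which Lemma \ref{module} applies, and
\begin{equation}\label{degF}
\deg\CF=\deg\CQ+\length\CR\leq\length\CR+O(1).
\end{equation}

Since $p$ is smooth at the generic point of $y$, the map $\CE\to\CF$ is injective. Fix an effective divisor $H$ on $B$ such that $\CM(H)$ is globally generated. The map $\CM\to\CF/\CE$ is generically surjective. So $\CF/\CE$ contains a copy of $\CO_B(-H)^{\oplus q}$ with torsion quotient, where $q=\dim Y-\dim X$. Therefore $\deg\CE\leq\deg\CF+q\deg H$. Together with \eqref{degF}, this gives \eqref{first}.

\subsection{Step 3: upper bound of the ramification}\label{step3}
\noindent\textbf{The length at each point.}
The image in $\CW$ of the support of $\Omega_{\CY/\CW}$ is not dense. So we can cover $\CW$ by finitely many affine open subsets $\CU_i$ and choose nonzero functions $v_i\in\CO(\CU_i)$ such that $v_i$ annihilates $\Omega_{\CY/\CW}$ on $\phi^{-1}(\CU_i)$. For general $x$, all the $v_i(w)$ are defined and nonzero. If $w(b)\in\CU_i$, then the stalk $\CR_b$ is killed by $v_i(w)$. It is also a quotient of $\CF_b$, so it is generated by $\dim Y$ elements. By Lemma \ref{mult} there is a constant $C_1$ with
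\begin{equation}\label{second}
\length\CR_b\leq C_1\qquad\text{for all }b\in B(k).
\end{equation}

\noindent\textbf{The number of points.}
We first observe that every rational function $u$ on $W$ satisfies
\begin{equation}\label{degree}
\deg u(w)=O(h_L(x))\qquad\text{for general }x.
\end{equation}
Indeed, the functions with this property form a field containing $K$. This field contains the coordinates of an affine open subset of $A$ meeting $f(X)$, because they pull back to rational functions on $X$. It contains their total derivatives of order at most $n$, because $\deg\delta g\leq2\deg g+O(1)$ for $g\in K$. By \ref{J3} it is the whole function field of $W$.

Apply Lemma \ref{tangent} to the restriction of $\phi$ over $B^\circ$. It gives a closed subset $\CZ\subset\CW^\circ$ of codimension at least 2 such that $B^\circ\cap\Supp\CR\subset w^{-1}(\CZ)$. Fix a finite affine cover of $\CW^\circ$, with coordinates on each member, and apply Lemma \ref{aux} to each member. For any given $N$, the resulting polynomials $P$ satisfy $P(w)\neq0$ for general $x$. Using \eqref{degree} for the coordinates, we obtain a constant $C_2$, \emph{independent of $N$}, such that for general $x$,
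\begin{equation}\label{third}
\#\Supp\CR\leq\#(B\setminus B^\circ)+\frac{C_2}{N}\,h_L(x).
\end{equation}

Combining \eqref{first}, \eqref{second} and \eqref{third}, we get
\[
h_{K_X}(x)\leq\frac{C_1C_2}{N}\,h_L(x)+O(1)
\]
for general $x$. Choosing $N\geq C_1C_2/\varepsilon$ completes the proof of Theorem \ref{vojta}.\qed

\section{Proof of the main theorem}\label{final}
In this section $K/k$ is as in Theorem \ref{main}. In particular it is a regular extension. We use the following two classical theorems over an algebraically closed field of characteristic 0. They follow from the complex case by the Lefschetz principle.
\begin{itemize}[leftmargin=*]
\item (Kawamata \cite[Theorem 13]{Kaw}.) Let $Y$ be a normal projective variety with a finite morphism to an abelian variety. Then $Y$ has a finite \'etale cover $A'\times Y'$, where $A'$ is an abelian variety and $\dim Y'$ is the Kodaira dimension of $Y$.
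\item (Matsumura \cite{Mat}.) A projective variety of general type has only finitely many birational automorphisms.
\end{itemize}

\begin{lemma}\label{const}
Let $X$ be a normal projective $K$-variety with a finite morphism $f\colon X\to A$ to an abelian variety. Let $V$ be a smooth $k$-variety with a $k$-point, and let $\psi\colon V_K\to X$ be a dominant morphism. Then there are a normal projective $k$-variety $T$, finite over an abelian variety over $k$, and an isomorphism $X\simeq T_K$ under which $\psi$ is the base change of a $k$-morphism $V\to T$.
\end{lemma}
\begin{proof}
Let $\ol V$ be a smooth projective compactification of $V$. The morphism $f\circ\psi$ extends to $\ol V_K$, since its target is an abelian variety. After translating $f$, we may assume that it sends a $k$-point of $V$ to 0. It then factors through a homomorphism ${\rm Alb}(\ol V)_K\to A$. By the universal property of the trace, it is the base change of a $k$-morphism $\ol V\to A_0$.

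Let $S\subset A_0$ be the image of this morphism, and let $\ol V\to S'\to S$ be the Stein factorization. Then $f(X)=S_K$, and $K(S'_K)$ is the algebraic closure of $K(S_K)$ in $K(V_K)$. Hence
\[
K(S_K)\subset K(X)\subset K(S'_K)=k(S')\otimes_{k(S)}K(S_K).
\]
The extension $K(S_K)/k(S)$ is regular, so base change along it does not alter the Galois group of the Galois closure of $k(S')/k(S)$. Therefore $K(X)=F\otimes_{k(S)}K(S_K)$ for a field $F$ between $k(S)$ and $k(S')$.

Let $T$ be the normalization of $S$ in $F$. Both $T_K$ and $X$ are the normalization of $S_K$ in $K(X)$, so they are isomorphic. The base change of $V\to S'\to T$ agrees with $\psi$ at the generic point, and hence everywhere.
\end{proof}

\begin{proposition}\label{dense}
Let $X$ be a normal projective $K$-variety of general type with a finite morphism to an abelian variety. Assume that $X(K)$ is Zariski dense. Then there are a normal projective $k$-variety $T$, finite over an abelian variety over $k$, and an isomorphism $X\simeq T_K$ such that $X(K)\setminus T(k)$ is not Zariski dense in $X$.
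\end{proposition}
\begin{proof}
We use induction on the transcendence degree $d$ of $K/k$. If $d=0$, then $K=k$ and there is nothing to prove.

Let $d=1$, and write $K=k(B)$ with $B$ a smooth projective curve over $k$. Corollary \ref{bounded}, applied over $K\ol k$, gives a proper closed subset $E\subset X$ such that the height is bounded on $(X\setminus E)(K)$. The sections of bounded degree of a projective model of $X$ over $B$ are parametrized by a $k$-scheme of finite type \cite{Gro}. Stratifying it, we find finitely many smooth $k$-varieties $V_i$, each with a $k$-point, and morphisms $\psi_i\colon V_{i,K}\to X$ such that
\[
(X\setminus E)(K)\subset\bigcup_i\psi_i(V_i(k)).
\]
After enlarging $E$ we may discard the $\psi_i$ which are not dominant. At least one remains, since $X(K)$ is dense. Lemma \ref{const} gives isomorphisms $X\simeq T_{i,K}$ under which $\psi_i(V_i(k))\subset T_i(k)$.

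The $k$-scheme $\Isom_k(T_1,T_i)$ is locally of finite type. By Matsumura's theorem it has finitely many $\ol K$-points, so it has dimension 0. Since $k$ is algebraically closed in $K$, all its $K$-points are $k$-points. Thus the isomorphism $T_{1,K}\simeq X\simeq T_{i,K}$ is defined over $k$, and the subsets $T_i(k)$ of $X(K)$ all coincide. We take $T=T_1$.

Let $d>1$. Choose an intermediate field $k_1$, algebraically closed in $K$, over which $K$ has transcendence degree 1. The case $d=1$ gives $X\simeq X_{1,K}$, where $X_1$ is a normal projective $k_1$-variety, finite over an abelian variety, and $X(K)\setminus X_1(k_1)$ is not dense. Then $X_1$ is of general type and $X_1(k_1)$ is dense in $X_1$. We conclude by applying the induction hypothesis to $X_1$ and $k_1/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y\subset X$ be a closed subvariety in which $\Sigma\cap Y$ is dense. It has a smooth $K$-point, so it is geometrically integral. It is also of general type. Otherwise, Kawamata's theorem for the normalization of $Y_{\ol K}$ would show that $Y_{\ol K}$ is covered by non-constant images of an abelian variety, and then $Y\subset\Sp(X)$.

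The normalization $Y'\to Y$ is an isomorphism over a dense open subset, so $Y'(K)$ is dense and Proposition \ref{dense} applies to $Y'$. We obtain a projective $k$-variety $T_Y$ and an isomorphism $Y'\simeq(T_Y)_K$ such that the points of $Y(K)$ not coming from $T_Y(k)$ lie in a proper closed subset of $Y$.

Put $\Sigma_0=\Sigma$. Given $\Sigma_i$, apply the above to each irreducible component $Y$ of the closure $\ol\Sigma_i$. Let $\Sigma_{i+1}$ be the set of points of $\Sigma_i$ which come from none of these $T_Y(k)$. Then $\ol\Sigma_{i+1}$ is nowhere dense in $\ol\Sigma_i$. So the process ends with $\Sigma_i=\emptyset$, and no subvariety occurs as a component at two different stages. The irreducible components of all the $\ol\Sigma_i$ are the required subvarieties $Z_1,\dots,Z_r$.
\end{proof}

\end{document}
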